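\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Isomorphisms of primitive quotients]{Isomorphisms of minimal primitive quotients without any integrality condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We solve the isomorphism problem for the minimal primitive quotients of a semisimple enveloping algebra, and identify their automorphism groups with groups of Poisson automorphisms. The method is to quantize Poisson isomorphisms which do not preserve the filtration.
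\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a complex semisimple Lie algebra with Cartan subalgebra $\h$ and Weyl group $W$. The minimal primitive quotients of $U(\g)$ are the algebras $U_\lambda=U(\g)/(\ker\chi_\lambda)$, $\lambda\in\h^*$, where the central characters are normalized by $\chi_{w\lambda}=\chi_\lambda$. Their classical counterparts are the Poisson algebras
\[
P_\lambda=S(\g)/\big(c-c(\lambda):c\in S(\g)^{\g}\big).
\]
For $\g=\mathfrak{sl}_2$, Dixmier \cite{di} proved that $U_\lambda\cong U_\mu$ only when $\mu=\pm\lambda$, and he found generators of $\Aut U_\lambda$. This raised the problem of classifying the algebras $U_\lambda$ for every $\g$. The difficulty is that an isomorphism need not respect the Poincar\'e--Birkhoff--Witt filtration.

Polo \cite{po} showed that $U_\lambda$ determines $W\lambda$ up to a diagram automorphism when $U_\lambda$ has a nonzero finite dimensional module, and left the general case open. Tikaradze \cite{ti} studied automorphisms of enveloping algebras through their action on the center modulo $p$, a method due to Tsuchimoto \cite{ts} and to Belov-Kanel and Kontsevich \cite{bk}. It is conjectured in \cite{bk} that the Weyl algebra and its Poisson counterpart have isomorphic automorphism groups; see \cite{do} for the Morita version and \cite{key} for an announced proof. Castellan \cite{ca} proposed the same comparison for conic symplectic singularities and established it for Kleinian singularities of types $A$ and $D$. Among nilpotent cones, this covers $\mathfrak{sl}_2$.

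In this article, we settle the isomorphism problem for all $\g$ and all $\lambda$, together with the comparison for all nilpotent cones. Primes will refer to a second semisimple Lie algebra $\g'$. We prove in Theorem \ref{main} that
\[
U_\lambda\cong U'_\mu\iff P_\lambda\cong P'_\mu\iff
\text{an isomorphism of root systems sends $\mu$ to $\lambda$},
\]
and that $\Aut U_\lambda\cong\Aut P_\lambda$. Both groups are isomorphic to a subgroup of finite index in $\Aut P_0$, which depends only on the diagram automorphisms fixing $W\lambda$.

The strategy resembles that of Tang and Yao \cite{ty}, who used Fedosov's work \cite{fe} to remove the projective structure from the deformation formula of Connes and Moscovici. When a symplectic map fails to preserve the auxiliary data of a quantization, the original and the transported data are still intertwined in a larger algebra, up to inner automorphisms. One can then work with objects which do not see this ambiguity. In \cite{ty} the auxiliary datum is a connection and the object is a crossed product. For us the datum is a filtration. In characteristic $p$, we intertwine two quantizations over a local field at infinity, and the object which does not see inner automorphisms is the reduced norm. The main new step is to join two filtrations by a chain of divisors along which this local theory applies. A count of dimensions along the chain then produces an actual isomorphism.

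Section 2 contains the local theory. In Section 3, we lift Poisson isomorphisms in large characteristic. In Section 4, we compute the parameter of the lift and prove the main theorem. The chain of divisors is constructed in the appendix, by pluripotential theory.

\section{Quantization along a divisor}
In this section, $k$ is an algebraically closed field of characteristic $p$.

\subsection{Local fields}
Let $F\supset k$ be a complete discretely valued field whose residue field is finitely generated of transcendence degree $2n-1$ over $k$. We write $\deg$ for the order of pole, and also for its extension to finite extensions of $F$. We write $\sigma(a)\in\gr F$ for the leading term of $a$.

A \emph{logarithmic basis} $u_1,\dots,u_{2n}$ consists of a uniformizer and lifts of a $p$-basis of the residue field. Every element of $F$ is uniquely a sum $\sum a_I^pu^I$, $0\le I_j<p$, and its degree is the largest degree of a term. The forms $d\log u_j$ are a basis of $\Omega^1_F$. The degree of a tensor is the largest degree of its coefficients in this basis or its dual. Since $\deg d\log a\le0$ for all $a$, this is independent of the basis, and pulling a form back to a finite extension does not raise its degree.

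We use Kato's description of the Brauer group \cite[\S9.2]{gs}. There is an additive map $\alpha\mapsto[\alpha]$ from $\Omega^1_F$ to $\mathrm{Br}(F)$, compatible with field extensions, which sends $a\,db$ to the algebra with relations $[\hat\eta,\hat y]=1$, $\hat\eta^p=a$, $\hat y^p=b$. Its kernel consists of the forms
\begin{equation}\label{kato}
\sum(a_j^p-a_j)\,d\log u_j+dg.
\end{equation}

\begin{lemma}\label{forms}
\begin{enumerate}
\item If $[\alpha]=0$, then $\deg d\alpha\le\max(0,p^{-1}\deg\alpha)$. This also holds over finite extensions of $F$.
\item If $d\alpha=0$ and $\deg\alpha<p$, then a finite unramified extension splits $[\alpha]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Keeping only the terms with $I=0$ defines a projection of $\Omega^1_F$ onto $\bigoplus F^p\,d\log u_j$. It kills exact forms and does not raise degrees.

(1) Write $\alpha$ as in (\ref{kato}) and put $m=\max\deg a_j$. The projection gives $pm\le\max(m,\deg\alpha)$. Now use $d\alpha=-\sum da_j\wedge d\log u_j$.

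(2) By Cartier's theorem, $\alpha=\sum a_j^p\,d\log u_j+dg$. The projection gives $p\deg a_j<p$, so $\deg a_j\le0$. The equations $b_j^p-b_j=a_j^p$ are therefore solvable in an unramified extension.
\end{proof}

Let $\omega\in\Omega^2_F$ be nondegenerate, with inverse bivector $\pi$. By a \emph{quantization} of $(F,\omega)$ we mean a central simple $F$-algebra of dimension $p^{2n}$ whose class is $[\alpha]$, with $d\alpha=\omega$ and $\deg\alpha<p$. We call the valuation \emph{good} if $\deg\pi\le-1$. On any quantization we put
\[
\Deg a=p^{1-n}\deg\Nrd(a).
\]

\begin{proposition}\label{local}
Let $D$ be a quantization, and assume that the valuation is good.
\begin{enumerate}
\item $D$ is a division algebra, $-\Deg$ is a valuation with integer values, and $\gr D$ is commutative. The formula $\tau(a)=\sigma(a)^p$ defines an injective ring homomorphism $\gr D\to\gr F$, and $\tau(a)^{p^{n-1}}=\sigma(\Nrd a)$.
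\item Any two quantizations become isomorphic over a finite unramified extension. Part (1) remains true there, and the isomorphism preserves $\Deg$ and $\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $L$ be a splitting field with $[L:F]\le p^n$. By Lemma \ref{forms}, the pullback of $\omega$ to $L$ has degree $<1$. Let $T_L,T_F$ be the lattices of derivations of degree $\le0$, and let $m$ be the rank of $T_L\to T_F\otimes\mathcal O_L$ modulo the maximal ideal. The image contains a direct summand $M$ of rank $m$, and the values of $\omega$ on $M\times M$ have degree $<1$. If $m>n$, some $v\in M$ of degree $0$ is $\omega$-orthogonal to a complement of $M$. Then $\deg\iota_v\omega<1$, and applying $\pi$ gives $\deg v<0$. Hence $m\le n$.

Let $\kappa_F\subset\kappa_L$ be the fraction fields of $\gr F\subset\gr L$. The leading terms of a logarithmic basis form a $p$-basis, and $d\log a$ reduces to $d\log\sigma(a)$. Thus $\Omega^1_{\kappa_L/\kappa_F}$ has dimension $2n-m\ge n$, and
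\[
p^n\le[\kappa_L:\kappa_F\kappa_L^p]\le[\kappa_L:\kappa_F]\le[L:F]\le p^n .
\]
So $[L:F]=p^n$ and $\kappa_L^p\subset\kappa_F$.

The first conclusion shows that $D$ is a division algebra. The valuation of $F$ therefore extends to $D$, with $\Deg=p\deg$. Every element lies in a maximal subfield, so the second conclusion gives $\sigma(a)^p\in\gr F$ for all $a$. By the Jacobson--Noether theorem, the residue ring of $D$ is a field, purely inseparable over that of $F$. Conjugation by a uniformizer of $D$ must act trivially on it. Hence $\gr D$ is commutative and $\tau$ is a homomorphism. Finally, write $a^p=c(1+b)$ with $c\in F$ and $\deg b<0$, and take reduced norms.

(2) Apply Lemma \ref{forms}(2) to the difference of the two $1$-forms. A logarithmic basis remains one in an unramified extension, so (1) applies there. The isomorphism is determined only up to an inner automorphism, but $\Deg$ and $\tau$ are expressed by the reduced norm.
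\end{proof}

\subsection{Primitive quotients modulo $p$}
Let $n$ be the number of positive roots of $\g$, and let $p$ be large. Fix a Chevalley basis. We denote its images in $P_\nu$ and $U_\lambda$ by $x_i$ and $\hat x_i$. The restricted powers are $x_i^{[p]}=e_ix_i$ with $e_i\in\{0,1\}$. We put $\wp\lambda=\lambda^p-\lambda$, computed in a basis of the weight lattice.

We recall some standard facts; see \cite[\S\S2, 3, 5]{bmr}. The varieties $X_\nu=\operatorname{Spec}P_\nu$ are normal of dimension $2n$, and $\gr U_\lambda=\gr P_\nu=P_0$. The variety $G\times_B(\nu+\mathfrak b^\perp)$ is a symplectic resolution of $X_\nu$. Its part over the big cell gives a birational Poisson embedding
\[
P_\nu\subset k[y_1,\dots,y_n,\eta_1,\dots,\eta_n].
\]
Likewise, twisted differential operators on the big cell give an embedding of $U_\lambda$ in the Weyl algebra $k\langle\hat y,\hat\eta\rangle$. Under $y_j=\hat y_j^p$ and $\eta_j=\hat\eta_j^p$, the two embeddings are related by
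\[
x_i=\hat x_i^p-e_i\hat x_i,\qquad \nu=\wp\lambda .
\]

Passing to $\gr$, we see that $U_\lambda$ is finite of rank $p^{2n}$ over $P_\nu$. So it has the same skew field of fractions as the Weyl algebra. The Brauer class of this skew field is $[\alpha]$, where $\alpha=\sum\eta_j\,dy_j$, and $d\alpha=\omega$ is the symplectic form. By normality, $P_\nu$ is the center of $U_\lambda$ and contains $\Nrd(U_\lambda)$.

The degree of polynomials is the order of pole $\deg_0$ along the divisor at infinity $E_0$ of $X_\nu$. It is good, because the bracket lowers degrees. By noetherian induction on the space of parameters over $\mathbb Z$, the $y_j,\eta_j$ are quotients of elements of $P_\nu$ whose degrees are bounded independently of $\nu$ and $p$. Thus Proposition \ref{local} applies at $E_0$. We have $\Deg_0\hat x_i=1$ and $\tau(\hat x_i)=\sigma(x_i)$. Since $\gr U_\lambda=P_0$, it follows that $\Deg_0$ is the usual degree on $U_\lambda$.

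We say that an isomorphism has \emph{degree} $\le d$ if it and its inverse send the generators to elements of degree $\le d$.

\begin{lemma}\label{center}
An isomorphism $\phi:U'_\mu\to U_\lambda$ restricts to an isomorphism $\phi^c:P'_{\wp\mu}\to P_{\wp\lambda}$ of the same degree. If $p$ is large compared with this degree, then $\phi^c$ is Poisson.
\end{lemma}
\begin{proof}
The first claim follows from $\phi^c(x_i')=\phi(\hat x'_i)^p-e'_i\phi(\hat x'_i)$. The form $\alpha-\phi^c\alpha'$ has trivial Brauer class, and its degree at $E_0$ is bounded independently of $p$. By Lemma \ref{forms}, $\beta=\omega-\phi^c\omega'$ has degree $\le0$. For $x,x'\in\g$, the value of $\beta$ on the Hamiltonian vector fields of $x,x'$ is then a regular function of degree $\le0$, hence a constant. We obtain a bilinear form on $\g$ whose kernel contains the stabilizers of all smooth points of $X_{\wp\lambda}$. These stabilizers span an ideal meeting every simple factor, so they span $\g$. Thus $\beta=0$.
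\end{proof}

\section{Lifting of Poisson isomorphisms}
In this section, we prove a converse of Lemma \ref{center}. We begin over $\C$, with a Poisson isomorphism $\gamma:P'_{\nu'}\to P_\nu$. Put $X=X_\nu$ and $f_i=\gamma(x'_i)$. The functions $x$ and $f$ define two projective closures $\bar X,\bar X'$ of $X$.

A \emph{model} is a smooth variety $Y$ dominating $\bar X'$, obtained from $\bar X$ by blowing up over the boundary and the singular locus, such that the preimage of these two sets is a simple normal crossing divisor $\sum E_i+\sum Z_l$. Here the $E_i$ are the components lying over the boundary. Among them are the divisors at infinity $E_0$ and $E_{0'}$ of $\bar X$ and $\bar X'$. Let $\deg_i$ be the order of pole along $E_i$, and put
\[
H_i=\max_j\deg_ix_j\ge1,\qquad H_i'=\max_j\deg_if_j\ge1 .
\]
Let $K_Y$ be the divisor of $\omega^n$. Its coefficients along the $Z_l$ are nonnegative, and we write $A_i-1$ for its coefficient along $E_i$. We call $E_i$ good if $\deg_i\pi<0$, that is, if $\pi$ vanishes along $E_i$ as a logarithmic bivector.

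The following result is proved in the appendix.

\begin{proposition}\label{chain}
There are a model $Y$, an integer $b$, a number $\epsilon>0$, and ample $\mathbb R$-divisors
\[
\Lambda_s=\sum\ell_i(s)E_i-Z,\qquad0\le s\le1,
\]
where $Z$ is a combination of the $Z_l$ with coefficients in $[0,1)$, with the following properties. Put $w_i=A_i+\ell_i$.
\begin{enumerate}
\item The $w_i$ are continuous and strictly increasing. For each $s$, at most one $w_i(s)$ is an integer.
\item We have $w_i(0)>H_i'$ and $w_i(1)>bH_i$ for all $i$, while $w_{0'}(0)<2$ and $w_0(1)<b+1$.
\item Let $g\in P_\nu$ and $m\ge1$. If for some $s$ and $j$
\begin{equation}\label{touch}
\tfrac1m\deg_ig\le w_i(s)+\epsilon\ \text{ for all }i,\qquad\tfrac1m\deg_jg\ge w_j(s)-\epsilon,
\end{equation}
then $E_j$ is good.
\end{enumerate}
\end{proposition}

We spread these data out over a finitely generated subring $R\subset\C$ and specialize by $R\to k$. After localizing $R$, we may assume that $p$ is large, that the special fiber is a model, and that the numbers $A_i,H_i,H_i',\deg_i\pi,\deg_i\alpha$ are unchanged. Any finite list of line bundles keeps the dimensions of its cohomology groups. In particular, the Kawamata--Viehweg vanishing theorem over $\C$ gives, also over $k$,
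\begin{equation}\label{kv}
H^1(Y,K_Y+\lceil\Lambda_s\rceil)=0\qquad(0\le s\le1).
\end{equation}

We now work over $k$, and take any $\lambda$ with $\wp\lambda=\nu$. Put $q=p^{n-1}$ and $\Deg_ia=q^{-1}\deg_i\Nrd a$ for $a\in U_\lambda$. Proposition \ref{local} applies to $\Deg_i$ when $E_i$ is good. The next lemma allows us to ignore the other divisors.

\begin{lemma}\label{contact}
After a further localization of $R$, the following holds. If $a\in U_\lambda$ satisfies $\Deg_ia\le w_i(s)$ for all $i$, with equality for $i=j$, then $E_j$ is good.
\end{lemma}
\begin{proof}
As in \cite{mu}, we use the Cartier operator to obtain sections whose degree does not depend on $p$. Choose $z_1,\dots,z_{2n}$ among the $x_i$ such that
\[
dz=dz_1\wedge\dots\wedge dz_{2n}=J\omega^n,\qquad 0\ne J\in P_\nu .
\]
Write $(\Nrd a)^m=\sum h_I^qz^I$ with $0\le I_l<q$ and rational functions $h_I$. Put $g_I=Jh_I$. If $\mathcal C$ is the Cartier operator, then
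\[
g_I\,\omega^n=\mathcal C^{n-1}\Big((\Nrd a)^m\prod_lz_l^{q-1-I_l}\,dz\Big).
\]
So $g_I$ is regular on the smooth locus of $X$, and lies in $P_\nu$. The operator $\mathcal C^{n-1}$ takes a pole of order $\le qe$ to a pole of order $\le e$. Hence $\deg_ig_I\le m\Deg_ia+C$ for all $i$ and $I$, where $C$ is independent of $a,m,p$. The expansion of $(\Nrd a)^m$ shows that $\deg_jg_I\ge m\Deg_ja-C$ for some $I$. If we fix $m\ge C/\epsilon$, this $g_I$ satisfies (\ref{touch}).

The existence of a solution of (\ref{touch}) is a strict inequality between the dimensions of two spaces of sections on $Y$. With $m$ fixed, only finitely many line bundles occur as $s$ and $j$ vary. After localizing $R$, the same inequality therefore holds over $\C$, and Proposition \ref{chain}(3) applies.
\end{proof}

\begin{lemma}\label{count}
The space $\{a\in U_\lambda:\Deg_{0'}a\le1\}$ has dimension at least $1+\dim\g'$.
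\end{lemma}
\begin{proof}
Consider
\begin{align*}
V_s&=\{g\in P_\nu:\deg_ig<w_i(s)\text{ for all }i\}=H^0(Y,K_Y+\lceil\Lambda_s\rceil),\\
\hat V_s&=\{a\in U_\lambda:\Deg_ia<w_i(s)\text{ for all }i\}.
\end{align*}
We have $\deg_ig\le H_i\deg_0g$ and $\deg_ig\le H'_i\deg_{0'}g$. By Proposition \ref{chain}(2), $V_0$ is spanned by $1$ and the $f_i$, and $\Deg_{0'}\le1$ on $\hat V_0$. For the same reason, $V_1$ and $\hat V_1$ consist of the elements of degree $\le b$, so they have equal dimensions.

We first show that $\hat V_s$ is a vector space. If $a\in\hat V_1\setminus\hat V_s$, let $s'\ge s$ be the largest parameter with $a\notin\hat V_{s'}$. Lemma \ref{contact} applies at $s'$, so $\Deg_ja\ge w_j(s)$ for some good $E_j$. Thus $\hat V_s$ is cut out of $\hat V_1$ by the inequalities at the good divisors, and these are linear conditions.

Put $\hat V_{s+}=\bigcap_{s'>s}\hat V_{s'}$, and define $V_{s+}$ similarly. It suffices to prove that for $s<1$
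\begin{equation}\label{jump}
\dim\hat V_{s+}/\hat V_s\le\dim V_{s+}/V_s,
\end{equation}
since summing over $s$ then gives $\dim\hat V_0\ge\dim V_0$.

Suppose the left side is nonzero. Any $a\in\hat V_{s+}\setminus\hat V_s$ has $\Deg_ja=w_j(s)$ for some $j$. This $E_j$ is good, so $w_j(s)$ is an integer, and $j$ is determined by $s$. Let
\[
B=K_Y+\lceil\Lambda_s\rceil+E_j .
\]
By (\ref{kv}), $V_{s+}/V_s=H^0(E_j,B|_{E_j})$. The map $\tau$ at $E_j$ embeds $\hat V_{s+}/\hat V_s$, semilinearly for the Frobenius of $k$, in the space of rational sections of $B|_{E_j}$. Since $\tau(a)^q=\sigma(\Nrd a)$, the divisor of $\tau(a)$ is the restriction to $E_j$ of
\[
B+q^{-1}\operatorname{div}\Nrd a .
\]
In this divisor, $E_j$ has coefficient $0$, each other $E_i$ has coefficient
\[
\lceil w_i(s)\rceil-1-\Deg_ia>-1,
\]
and the remaining coefficients are nonnegative. The other $E_i$ cut out a reduced divisor on $E_j$. So all coefficients of the divisor of $\tau(a)$ exceed $-1$. They are integers, hence $\tau(a)$ is regular. This proves (\ref{jump}).
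\end{proof}

\begin{theorem}\label{lift}
Given $\g,\g',d$, the following holds over every algebraically closed field $k$ of sufficiently large characteristic. Let $\gamma:P'_{\nu'}\to P_{\wp\lambda}$ be a Poisson isomorphism of degree $\le d$. There is exactly one Lie homomorphism $\g'\to U_\lambda$, $x_i'\mapsto a_i$, such that
\begin{equation}\label{root}
a_i^p-e_i'a_i=\gamma(x_i').
\end{equation}
It induces an isomorphism $\phi:U'_\mu\to U_\lambda$ for some $\mu$ with $\wp\mu\in W'\nu'$, and $\phi^c=\gamma$.
\end{theorem}
\begin{proof}
The triples $(\nu,\nu',\gamma)$ are the points of a scheme of finite type over $\mathbb Z$. By noetherian induction, it suffices to treat a dense open subset of each integral subscheme whose function field has characteristic zero. We may therefore assume that we are in the situation of the two lemmas.

Filter $U_\lambda$ by $\Deg_{0'}$, and use $\sigma$ and $\tau$ at $E_{0'}$. We have $\tau(a)^q=\sigma(\Nrd a)\in P'_0$, and $P_0'$ is normal. So $\tau$ embeds $\gr U_\lambda$ in $P_0'$. In particular, elements with $\Deg_{0'}\le0$ are scalars. By Lemma \ref{count}, $\tau$ is onto in degree $1$, hence bijective. Choose $a_i\in U_\lambda$ with $\tau(a_i)=\sigma(f_i)$. These elements generate $U_\lambda$.

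We read off their commutators in a larger algebra. Choose $\mu_1$ with $\wp\mu_1=\nu'$. Then $U_\lambda$ and $U'_{\mu_1}$ give two quantizations of the local field at $E_{0'}$. Identify them over an unramified extension by Proposition \ref{local}(2). Then $\tau(a_i)=\tau(\hat x_i')$, so $\Deg_{0'}(a_i-\hat x_i')\le0$. Commutators lower $\Deg_{0'}$ by at least one. Therefore
\[
\Deg_{0'}\Big([a_i,a_j]-\sum_lc_{ij}^la_l\Big)\le0,
\]
where $c_{ij}^l$ are the structure constants of $\g'$. These differences are scalars. As $H^2(\g',k)=0$ for large $p$, we can remove them by adding scalars to the $a_i$.

We obtain a surjection $U(\g')\to U_\lambda$. The generators of the Harish-Chandra center have degree $<p$, so their images are central with $\deg_{0'}<1$, and are scalars. The surjection thus factors through a map $\phi:U'_\mu\to U_\lambda$. It is bijective on $\gr$, hence an isomorphism.

The central element $\phi^c(x_i')=a_i^p-e_i'a_i$ has leading term $\sigma(f_i)$, so it equals $f_i+\kappa_i$ with $\kappa_i\in k$. By Lemma \ref{center}, $\phi^c$ is Poisson. Since $\g'=[\g',\g']$, all $\kappa_i$ vanish. This proves existence. Finally, (\ref{root}) forces $\tau(a_i)=\sigma(f_i)$. Two solutions therefore differ by scalars, which again vanish because $\g'=[\g',\g']$.
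\end{proof}

\section{The isomorphism problem}
Theorem \ref{lift} determines only $\wp\mu$. We now compute $\mu$ itself when both centers are nilpotent cones.

The origin is the only point of $X_0$ at which the Poisson bracket vanishes. So a Poisson isomorphism $\gamma:P_0'\to P_0$ has an expansion
\[
\gamma(x')=\gamma_1(x')+\gamma_2(x')+\cdots,\qquad x'\in\g',
\]
in homogeneous terms of positive degree, and $\gamma_1:\g'\to\g$ is an isomorphism of Lie algebras. We denote by $\bar\gamma$ the induced isomorphism of Dynkin diagrams, regarded as a linear map $\h'^*\to\h^*$.

\begin{proposition}\label{param}
In Theorem \ref{lift}, suppose that $\wp\lambda=0$ and $\nu'=0$. Then $\bar\gamma\mu\in W\lambda$.
\end{proposition}
\begin{proof}
The formula $\gamma^t(x')=\sum_jt^{j-1}\gamma_j(x')$ defines Poisson isomorphisms of degree $\le d$ for all $t\in k$. Let $\mu(t)$ be the parameter of the lift of $\gamma^t$. It lies in the finite set $\h'^*(\F_p)/W'$.

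On tuples of elements of degree $\le d$ in $U_\lambda$, consider the polynomial map
\[
(a_i)\longmapsto(a_i^p-e_i'a_i).
\]
Its homogeneous part of degree $p$ vanishes only at $0$, because $U_\lambda$ is a domain. So the map is finite. The tuples which define a homomorphism $U'_\mu\to U_\lambda$ form a closed set, and its image is closed. By the uniqueness in Theorem \ref{lift}, each fiber of $t\mapsto\mu(t)$ is closed. The affine line is connected, so $\mu(t)$ is constant.

At $t=0$, the lift is the isomorphism of Lie algebras whose matrix entries are the $p$-th roots of those of $\gamma_1$. It induces the same isomorphism of diagrams as $\gamma_1$.
\end{proof}

We return to characteristic zero as in \cite{ts}. A nonprincipal ultraproduct $\mathbb K$ of the fields $\bar\F_p$ is algebraically closed of characteristic zero and has the cardinality of the continuum. So we may identify it with $\C$. This provides an additive map $\wp$ on $\h^*$, which commutes with isomorphisms of root systems and maps every rational subspace onto itself.

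The identification can be chosen so that $\wp$ kills any given finite set of weights. Indeed, let $R$ be the ring generated by their coordinates, and list its nonzero elements $r_1,r_2,\dots$. Each $R[1/(r_1\cdots r_j)]$ has a homomorphism to a number field, and hence to $\F_p$ for infinitely many $p$. Choose one for each $j$, with distinct primes $p_j$. This embeds $R$ in an ultraproduct of the $\F_{p_j}$, and the embedding extends to an isomorphism $\C\to\mathbb K$.

Isomorphisms of degree $\le d$ are described by finitely many polynomial equations. By \L o\'s's theorem, Lemma \ref{center}, Theorem \ref{lift} and Proposition \ref{param} give the following for each identification.
\begin{enumerate}
\item[(I)] An isomorphism $\phi:U'_\mu\to U_\lambda$ induces a Poisson isomorphism $\phi^c:P'_{\wp\mu}\to P_{\wp\lambda}$ of the same degree, compatibly with composition.
\item[(II)] Given $\lambda$, every Poisson isomorphism $\gamma:P'_{\nu'}\to P_{\wp\lambda}$ equals $\phi^c$ for exactly one pair $(W'\mu,\phi)$, and $\wp\mu\in W'\nu'$.
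\item[(III)] If moreover $\wp\lambda=0$ and $\nu'=0$, then $\bar\gamma\mu\in W\lambda$.
\end{enumerate}

\begin{theorem}\label{main}
Let $\g,\g'$ be complex semisimple Lie algebras, $\lambda\in\h^*$ and $\mu\in\h'^*$. The following are equivalent.
\begin{enumerate}
\item[(a)] $U_\lambda$ and $U'_\mu$ are isomorphic $\C$-algebras.
\item[(b)] $P_\lambda$ and $P'_\mu$ are isomorphic Poisson algebras.
\item[(c)] An isomorphism of root systems sends $\mu$ to $\lambda$.
\end{enumerate}
Furthermore, there are group isomorphisms, preserving degrees,
\[
\Aut U_\lambda\cong\Aut P_\lambda\cong\mathcal G_\lambda:=\{\gamma\in\Aut P_0:\bar\gamma\lambda\in W\lambda\},
\]
where automorphisms of Poisson algebras preserve the bracket.
\end{theorem}
\begin{proof}
Clearly (c) implies (a) and (b). Assume (a), and choose an identification with $\wp\lambda=0$ and $\wp\mu=0$. Then (I) and (III) give (c). With such an identification, (I)--(III) also show that $\phi\mapsto\phi^c$ is an isomorphism $\Aut U_\lambda\to\mathcal G_\lambda$. These conclusions are statements about algebras over $\C$, so we may use them with any other identification.

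Assume (b), and choose $\lambda_1$ with $\wp\lambda_1=\lambda$. By (II), $U_{\lambda_1}\cong U'_{\mu_1}$ for some $\mu_1$ with $\wp\mu_1\in W'\mu$. As (a) implies (c), an isomorphism of root systems sends $\mu_1$ to $\lambda_1$. Applying $\wp$ gives (c).

It remains to compute $\Aut P_\lambda$. Let $\tilde W$ be the automorphism group of the root system and $\tilde W_\lambda$ the stabilizer of $\lambda$. The fixed space of $\tilde W_\lambda$ is rational, so we can choose $\lambda_1$ in it. Then $\tilde W_{\lambda_1}=\tilde W_\lambda$, and hence $\mathcal G_{\lambda_1}=\mathcal G_\lambda$. By (II) and the first part, every element of $\Aut P_\lambda$ lifts to an isomorphism $U_{g\lambda_1}\to U_{\lambda_1}$ with $g\in\tilde W$ and $g\lambda\in W\lambda$. Thus $g\in W\tilde W_\lambda$ and $U_{g\lambda_1}=U_{\lambda_1}$. We conclude that $\Aut P_\lambda\cong\Aut U_{\lambda_1}\cong\mathcal G_\lambda$.
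\end{proof}

\begin{remark}
For $\g=\mathfrak{sl}_r$, the theorem says that $U_\lambda\cong U_\mu$ if and only if $\mu$ is a permutation of $\lambda$ or of $-\lambda$. If the Dynkin diagram has no symmetry, all the groups $\Aut U_\lambda$ are isomorphic. Our group isomorphisms use identifications $\C\cong\mathbb K$, and we do not prove that they are independent of these choices.
\end{remark}

\section{Appendix: the chain of divisors}
In this appendix we prove Proposition \ref{chain}. We interpolate between the two filtrations by a plurisubharmonic (psh) envelope. In the first part, we show that the Poisson bivector is small for the Hessian of this envelope. In the second, we transfer the estimate to other psh functions. In the third, we approximate the envelope by divisors.

\subsection{The envelope}
We work on $V=\g^*$, with its linear Poisson bivector $\pi$. Write $X=\{c=0\}$, where $c$ is a tuple of Casimir polynomials generating the ideal of $X$. Extend the $f_i$ to $V$, and append elements of the ideal $(c)$ to the tuple $f$ until it generates $\C[V]$. Put
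\[
h=\log(1+|x|^2),\qquad h'=\log(1+|f|^2).
\]
There is $N\ge1$ with $h\le Nh'+C$ and $h'\le Nh+C$. Modulo $(c)$, each $\{f_i,f_j\}$ is linear in $f$. Hence, for a large integer $m_0$,
\begin{equation}\label{bracket}
\sum|\{f_i,f_j\}|^2\le Ce^{h'+u},\qquad u=\log(1+|c|^2e^{m_0h'}).
\end{equation}
We identify real $(1,1)$-forms with Hermitian forms. For $\theta=\sum|dg_i|^2$, put $|\pi|^2_\theta=\sum|\{g_i,g_j\}|^2$. At each point this depends only on $\theta$ and increases with $\theta$. It is unchanged if a multiple of $|dc|^2$ is added to $\theta$.

Put $t_0=n+\frac32$. Choose an integer $b$ such that $a=b+n+\frac12\ge Nt_0$, and put $t_1=Na$. For $t_0\le t\le t_1$ and $0\le\eta\le1$, let
\[
\rho_t^\eta=\min(\rho_1,\rho_2),\qquad\rho_1=ah,\quad\rho_2=th'+2Na\,u+Na\log(1+\eta|f|^2).
\]
Let $L_t^\eta$ be the largest psh function below $\rho_t^\eta$. We omit $\eta$ when it is zero. Then $0\le L_t^\eta\le ah$, and $L_t^\eta$ decreases to $L_t$ as $\eta\to0$. For $\eta>0$, we have $\rho_t^\eta=ah$ outside a compact set, so $L_t^\eta\ge ah-C_\eta$. At the two ends,
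\begin{equation}\label{ends}
L_{t_0}=t_0h'+O(1),\qquad L_{t_1}=ah+O(1)\qquad\text{on }X.
\end{equation}
For $t\le t'$, the inequalities $\rho_t\le\rho_{t'}\le(t'/t)\rho_t$ give
\begin{equation}\label{lip}
0\le L_{t'}-L_t\le(t'/t-1)ah .
\end{equation}

We need two classical results. All means are taken over the unit circle.
\begin{itemize}
\item (Poletsky \cite{pol}.) The largest psh minorant of a continuous function $\rho\ge0$ on $V$ takes at $z$ the value $\inf\int\rho\circ\varphi$, where $\varphi$ runs over holomorphic maps of the closed unit disc to $V$ with $\varphi(0)=z$.
\item (Wiener and Masani \cite{wm}.) A measurable positive definite matrix function on the circle, bounded together with its inverse, equals $M^*M$ almost everywhere, where $M$ and $M^{-1}$ are bounded and holomorphic in the disc.
\end{itemize}
The use of this factorization along discs is familiar from complex interpolation \cite{cs}, and the bound on second differences below is in the spirit of \cite{bt}.

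\begin{lemma}\label{hess}
For $\eta>0$, the function $L=L_t^\eta$ is $C^{1,1}$. Almost everywhere on the smooth locus of $X$, its restriction satisfies
\[
|\pi|^2_{dd^cL}\le Ce^{-\delta h},\qquad\delta=1/(2N),
\]
where $C$ is independent of $\eta$.
\end{lemma}
\begin{proof}
We use $dd^c\log(1+|g|^2)\le|dg|^2/(1+|g|^2)$ for a tuple $g$ of polynomials. In the case of $u$, the entries of $g$ are multiples of the $c_jf^I$ with $|I|\le m_0$. We get $dd^c\rho_i\le\theta_i$, where
\[
\theta_1=ae^{-h}|dx|^2,\qquad\theta_2=C\big(e^{-h'}|df|^2+e^{m_0h'}|dc|^2\big).
\]
Both forms are positive definite and independent of $\eta$. We have $|\pi|^2_{\theta_1}\le Ce^{-h}$, and $|\pi|^2_{\theta_2}\le Ce^{u-h'}$ by (\ref{bracket}). Hence
\begin{equation}\label{small}
\log|\pi|^2_{\theta_i}\le C-\frac hN+\frac{\rho_i}{2Na},\qquad i=1,2.
\end{equation}

Fix $z\in V$ and a disc $\varphi$ centered at $z$. At each point of the circle, choose measurably an index $i$ with $\rho_t^\eta(\varphi)=\rho_i(\varphi)$. Factor $\theta_i(\varphi)=M^*M$, and put
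\[
\Theta=M(0)^*M(0),\qquad G=M^{-1}M(0).
\]
Then $G(0)=1$, and $G^*\theta_i(\varphi)G=\Theta$ on the circle. The index $2$ occurs only when $\varphi$ lies in a fixed compact set. Since $|Mv|^2$ is subharmonic, $\Theta\le\int\theta_i(\varphi)\le C_\eta$.

For $v\in V$, the disc $\varphi+Gv$ is bounded and centered at $z+v$. So
\[
L(z+v)\le\int\rho_i(\varphi+Gv).
\]
On the circle, the $\theta_i$-length of $Gv$ is at most $C_\eta|v|$. The first three derivatives of $\rho_i$, measured by $\theta_i$, are bounded on $\theta_i$-balls of a fixed radius around the points where the index $i$ occurs. This follows from the formula for $h$ when $i=1$, and from compactness when $i=2$. Taylor's formula now gives
\begin{equation}\label{taylor}
L(z+v)\le Q(v)+C_\eta|v|^3\qquad(|v|\le1/C_\eta).
\end{equation}
Here $Q$ is a real polynomial of degree $\le2$, with constant term $\int\rho_t^\eta(\varphi)$ and other coefficients bounded by $C_\eta$. Moreover $dd^cQ\le\Theta$.

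The function $(\Lambda^2M)\,\pi(\varphi)$ is bounded and holomorphic in the disc, so the logarithm of its norm is subharmonic. By (\ref{small}) and $\int h(\varphi)\ge h(z)$,
\[
\log|\pi(z)|^2_\Theta\le\int\log|\pi(\varphi)|^2_{\theta_i}\le C-\frac{h(z)}N+\frac{Q(0)}{2Na}.
\]
Now let $\varphi$ run through a minimizing sequence, and pass to a limit of the polynomials $Q$. We obtain (\ref{taylor}) with $Q(0)=L(z)\le ah(z)$ and $|\pi(z)|^2_{dd^cQ}\le Ce^{-\delta h(z)}$.

In particular, $L(z+v)+L(z-v)-2L(z)\le C_\eta|v|^2$ for small $v$. As $L$ is subharmonic, all its second derivatives are bounded. Its restriction to the smooth locus of $X$ is twice differentiable almost everywhere. At such a point, (\ref{taylor}) gives $dd^cL\le dd^cQ$ on the tangent space of $X$. Since $\pi$ is tangent to $X$, the lemma follows.
\end{proof}

\subsection{An integral inequality}
Put $dV=(\omega\wedge\bar\omega)^n$ on $X$. The next lemma was suggested by the principle of Kebekus and Schnell \cite{ks} that forms of top degree control those of lower degree.

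\begin{lemma}\label{stokes}
Let $\psi$ be a smooth psh function on $V$ such that $\psi\le a'h+C$ on $X$ for some $a'<a$. Then
\[
\int_Xe^{\psi-L_t}|\pi|^2_{dd^c\psi}\,dV\le C\int_Xe^{\psi-L_t-\delta h}\,dV.
\]
\end{lemma}
\begin{proof}
We integrate on the symplectic resolution of $X$. There $T=(\omega\wedge\bar\omega)^{n-1}$ is smooth, closed and positive, and $\theta^2\wedge T$ is a constant multiple of $|\pi|^2_\theta\,dV$. For $\eta>0$, the function $v=\psi-L_t^\eta$ tends to $-\infty$ at infinity. If $\chi$ is smooth, increasing and zero near $-\infty$, integration by parts gives
\[
\int\chi(v)\big((dd^c\psi)^2-(dd^cL_t^\eta)^2\big)\wedge T=-\int\chi'(v)\,dv\wedge d^cv\wedge dd^c(\psi+L_t^\eta)\wedge T\le0 .
\]
Let $\chi$ increase to the exponential function and apply Lemma \ref{hess}. This proves the inequality for $L_t^\eta$. Now let $\eta\to0$ and use monotone convergence.
\end{proof}

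\subsection{Proof of Proposition \ref{chain}}
Fix $\epsilon>0$ with $10\epsilon<\delta$.

\subsubsection{Approximation}
We follow Demailly's method \cite{de}. The Ohsawa--Takegoshi theorem \cite{ot,oh} provides $\beta,C$, depending only on $\dim V$, with the following property. For every psh function $\varphi$ on $V$ which is finite at $0$, there is an entire function $g$ with $g(0)=1$ and $\int|g|^2e^{-\varphi-\beta h}\le Ce^{-\varphi(0)}$. The integral is for Lebesgue measure, and we may take $\beta>\dim V$.

Let $\mathcal H_t$ be the Hilbert space of entire functions with $\int|g|^2e^{-mL_t-\beta h}<\infty$. It contains $1$ and increases with $t$. Let $B_t$ be the sum of $|g|^2$ over an orthonormal basis. Translating the extension theorem to an arbitrary point gives
\[
\log B_t\ge mL_t-\beta h-C.
\]
On the other hand, $\rho_t$ varies by a bounded amount on the ball of radius $e^{-\beta'h(z)}$ around $z$, for a suitable $\beta'$. The mean value inequality gives $\log B_t\le m\rho_t+\beta''h+C_m$, with $\beta''$ independent of $m$ and $t$. So $\mathcal H_t$ is a finite dimensional space of polynomials. Since $h\le N\rho_t+C$ and $\log B_t$ is psh, the definition of $L_t$ gives
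\[
\log B_t\le(m+\beta''N)L_t+C_m.
\]
We can therefore fix $m$ so that $|L_t-\frac1m\log B_t|\le\epsilon h+C$ for all $t$.

\subsubsection{The divisors}
By (\ref{lip}), we can subdivide $[t_0,t_1]$ so that $L_t$ varies by at most $\epsilon h$ on each piece. Choose a model $Y$ resolving the linear systems $\mathcal H_t|_X$ at the points of subdivision. For these $t$, the divisors
\[
\frac1m\sum_i\Big(\max_{g\in\mathcal H_t}\deg_ig\Big)E_i
\]
are nef and increase with $t$. Join them by a piecewise linear path, parametrized by $s\in[0,1]$.

Since $Y$ is obtained by blowing up $\bar X$, it has an ample divisor $G$ supported on $\sum E_i+\sum Z_l$, with positive coefficients along the $E_i$ and nonpositive ones along the $Z_l$. Add a small multiple of $G$ to our path. Then add $\sum(\kappa s+\kappa_i)E_i$, where $\kappa>0$ and the $\kappa_i$ are much smaller, and the $\kappa_i$ are generic. This defines ample divisors $\Lambda_s$ satisfying (1).

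Let $z_i$ be local equations of the $E_i$. Locally on $Y$, we have $h=\sum H_i\log|z_i|^{-2}+O(1)$, and similarly for $h'$. For each $s$ there is a $t$ such that
\begin{equation}\label{approx}
\Big|L_t-\sum\ell_i(s)\log|z_i|^{-2}\Big|\le3\epsilon h+C .
\end{equation}
We can take $t=t_0$ for $s=0$, and $t=t_1$ for $s=1$.

Complete the fibers of $G\times_B(\nu+\mathfrak b^\perp)$ to projective spaces. The result is a resolution of $\bar X$ on which the hyperplane at infinity pulls back to a smooth divisor. The form $\omega^n$ has a pole of order $n+1$ along this divisor and no other zeros or poles. Logarithmic forms remain logarithmic under pullback, so $A_i\ge-nH_i$, with $A_0=-n$. In the same way, $A_i\ge-nH_i'$ and $A_{0'}=-n$. By (\ref{ends}) and (\ref{approx}),
\[
\big|\ell_i(0)-(n+\tfrac32)H_i'\big|\le3\epsilon NH_i',\qquad\big|\ell_i(1)-(b+n+\tfrac12)H_i\big|\le3\epsilon H_i .
\]
Since $H_0=H'_{0'}=1$ and $3\epsilon N<\frac12$, this proves (2).

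\subsubsection{Good divisors}
Let $g,m,s,j$ now be as in (\ref{touch}), and choose $t$ as in (\ref{approx}). Let $v_1,v_2,\ldots\in P_\nu$ be a basis of sections of a very ample multiple of the divisor $G$. Extend $g$ and the $v_l$ to polynomials on $V$, and put
\[
h_G=\log\Big(9+\sum|v_l|^2\Big),\qquad
\psi=\frac1m\log(1+|g|^2)+5\epsilon h+\kappa'(h_G-\log h_G).
\]
Here $\kappa'>0$ is so small that $\kappa'h_G\le\epsilon h+C$ on $X$. The function $\psi$ is smooth and psh, because $h_G\ge2$ and
\begin{equation}\label{metric}
dd^c(h_G-\log h_G)\ge\tfrac12dd^ch_G+h_G^{-2}\,dh_G\wedge d^ch_G .
\end{equation}
By (2), $\deg_0g<m(b+1+\epsilon)$. Hence $\psi\le(b+1+7\epsilon)h+C$ on $X$, and Lemma \ref{stokes} applies.

Locally on $Y$, the density of $dV$ is at most $C\prod|z_i|^{2A_i-2}$. The $w_i(s)$ are positive, so (\ref{touch}) and (\ref{approx}) give
\[
\psi-L_t\le\sum A_i\log|z_i|^{-2}+10\epsilon h+C.
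\]
As $10\epsilon<\delta$, the right side in Lemma \ref{stokes} is finite. Hence so is the left side.

Consider the left side near a general point of $E_j$. There the density of $dV$ is comparable with $|z_j|^{2A_j-2}$, and
\[
\psi-L_t\ge(A_j+\epsilon H_j)\log|z_j|^{-2}-C.
\]
Also, $h_G$ is a positive multiple of $\log|z_j|^{-2}$ plus a smooth strictly psh function. By (\ref{metric}), $dd^c\psi$ dominates $(\log|z_j|)^{-2}$ times a smooth metric on $T_Y(-\log E_j)$. The integrand is therefore at least a positive multiple of
\[
|z_j|^{-2-2(\epsilon H_j+\deg_j\pi)}(\log|z_j|)^{-4}.
\]
Its integrability forces $\deg_j\pi\le-\epsilon H_j<0$. So $E_j$ is good, which proves (3). \qed

\end{document}
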